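\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On the ordinarity of general curves in a projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\wC}{\widetilde{C}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$. We show that a general complete intersection curve in $Y$ of sufficiently large multidegree is ordinary if and only if Frobenius is bijective on $H^1(Y,\cO_Y)$. Thus ordinarity passes from a surface to its general hypersurface sections of large degree, and every ordinary abelian variety is a quotient of an ordinary Jacobian. The proof works with coefficients in the rank one summands of an abelian prime-to-$p$ covering $X\to Y$ of surfaces. It gives the $a$-number of the preimage in $X$ of a general curve of large degree and, under a vanishing condition on closed $1$-forms, its Newton polygon. There is no restriction on $p$.
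\end{abstract}

\begin{center}{\bf Introduction}\end{center}

Let $k$ be an algebraically closed field of characteristic $p>0$. Koblitz \cite{kob} proved that a general complete intersection in ${\mathbb P}^n_k$ has an invertible Hasse--Witt matrix, and Illusie \cite{ill} proved that it is ordinary. One would like to have a Bertini theorem of this kind for other ambient varieties: if $Y$ is ordinary, is a general hypersurface section of large degree ordinary? To our knowledge this has been open already for surfaces. Illusie's method degenerates a hypersurface to a union of ordinary ones of smaller degree, so it needs ordinary sections to start from. These are not readily available. For example, on the Fermat surface of degree $p+1$ every smooth plane section has Hasse--Witt matrix zero.

Our first purpose is to answer the question for surfaces, and more generally for complete intersection curves in any dimension. We show that a general such curve $C\subset Y$ of large multidegree satisfies
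$$\dim\ker\big(F\,|\,H^1(C,\cO_C)\big)=\dim\ker\big(F\,|\,H^1(Y,\cO_Y)\big).$$
In particular $C$ is ordinary if $Y$ is. It is also ordinary whenever $H^1(Y,\cO_Y)=0$, even if $Y$ is supersingular. We do not settle the question for sections of dimension at least two.

Our second purpose is to prove such a theorem for an abelian prime-to-$p$ covering $X\to Y$ of surfaces. We determine the $a$-number of the preimage $\wC\subset X$ of a general curve $C\subset Y$ of large degree. If certain closed $1$-forms on $X$ vanish, we show that $\wC$ is $\mu$-ordinary, that is, its Newton polygon is the lowest one permitted by the group action. The closest earlier results concern coverings of a pointed curve which is generic in moduli. Bouw \cite{bouw} determined their $p$-rank for large $p$. For coverings of ${\mathbb P}^1$, generic $\mu$-ordinarity was proved by Lin, Mantovan and Singhal \cite{lms} for at most five branch points and large $p$, and by Blache \cite{bla} in general. Here the covering of surfaces is arbitrary and fixed, and the curve moves only in a linear system.

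To treat coverings we split the direct image of $\cO_X$ into summands of rank one, permuted by Frobenius, as Grosse-Kl\"onne \cite{gk} does for logarithmic crystals; these are explicit line bundles with connection. With or without a covering, we degenerate $C$ to a union $C_1\cup C_2$, as in \cite{ill}, but allow both components to be non-ordinary. The derivative of Frobenius in a smoothing direction is a bilinear form on differentials of the two components. The new point is that this form acquires a pole when $C_1$ and $C_2$ become tangent. Since the summands have rank one, so has the residue: it measures the difference of the two differentials along the common tangent line. Hence doubling the degree increases the relative rank of Frobenius, in the sense that its corank drops, unless the value of the relevant differentials on a tangent line is independent of the curve. In that case they come from the surface.

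Section \ref{eigen} sets up the summands and the subspaces of their cohomology on which we study Frobenius. In section \ref{smooth} we compute the bilinear form and its pole. In section \ref{descent} we descend differentials from the curves to the surface. Section \ref{newton} contains the theorems on coverings, and section \ref{ordin} the applications to ordinarity.\\

{\it Notations:} ``General'' means ``in a dense open subset''. The meaning of ``large'' may depend on all data fixed before. The rank of a $p$-linear map is that of its linearization. A rational differential form is {\it exact} if it is the differential of a rational function. For a smooth surface $Y$, a {\it contact element} $\xi=(P,\ell)$ is a point $P\in Y$ with a line $\ell\subset T_PY$; we also view it as a subscheme of length two. The contact elements form a ${\mathbb P}^1$-bundle $\TT\to Y$. The line bundle $\cO_{\TT}(1)$ with fibres $\ell^{\vee}$ has direct image $\Omega^1_Y$.

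\section{Rank one summands and Frobenius}
\label{eigen}

Until the end of section \ref{newton}, $Y$ is a smooth connected projective surface with a very ample line bundle $L$. Let $T$ be an abelian group of order $t$ prime to $p$, and let $\pi:X\to Y$ be a finite $T$-Galois covering with $X$ normal and connected. Let $D\subset Y$ be the reduced branch curve. The case $T=1$ is allowed. We have
$$\pi_*\cO_X=\bigoplus_{\chi:T\to k^{\times}}\cL_{\chi}$$
with line bundles $\cL_{\chi}$. Exterior differentiation gives a connection on $\cL_\chi$, and Frobenius maps $\cL_{\chi}$ to $\cL_{\chi^p}$. For a Kummer covering with $D$ a normal crossings divisor, these are the reductions modulo $p$ of the crystals $E(j)$ of \cite[\S1]{gk}.

Over a smooth point of $D$, the covering is \'etale locally given by $z^s=x$, where $x$ is an equation of $D$. There $\cL_\chi$ is generated by $z^a$ for some $0\le a<s$. Let $D_\chi$ be the union of the components of $D$ with $a\ne0$, and put
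$$\cN_\chi=\cL_\chi(D_\chi)=\cL_{\chi^{-1}}^{-1}.$$
Sections of $\cN_\chi\otimes\Omega^1_Y$ are rational $1$-forms on $X$. We write
$$E_\chi\subset Z_\chi\subset H^0(Y,\cN_\chi\otimes\Omega^1_Y)$$
for the subspaces of exact and of closed forms.

Let ${\mathcal P}_m\subset|L^m|$ be the open set of curves $C$ with at worst nodes for which $C\cap D$ is reduced. For such $C$, the curve $\wC=\pi^{-1}(C)$ lies in the smooth locus of $X$. It is nodal, it is connected because it is ample, and it is smooth if $C$ is. The $\chi$-eigenspaces of $H^1(\wC,\cO)$ and $H^0(\wC,\omega_{\wC})$ are
$$Q_\chi(C)=H^1(C,\cL_\chi),\qquad\Omega_\chi(C)=H^0(C,\cN_\chi\otimes\omega_C).$$
They form vector bundles on ${\mathcal P}_m$, and $\Omega_{\chi^{-1}}$ is dual to $Q_\chi$.

Consider $F:Q_\chi\to Q_{\chi^p}$. Suppose that $v=[v_{\mu\nu}]$ satisfies $Fv=0$. Then $v_{\mu\nu}^p=u_\nu-u_\mu$ for a cochain $(u_\mu)$, and the $du_\mu$ define an element $\alpha_v\in\Omega_{\chi^p}$. Applied to the linearization of $F$, this construction works in families and commutes with base change. If $C$ is smooth, then by \cite{ser} the map $v\mapsto\alpha_v$ is a $p$-linear bijection from $\ker F$ onto the exact forms in $\Omega_{\chi^p}(C)$, and the annihilator of $FQ_\chi(C)$ consists of the exact forms in $\Omega_{\chi^{-p}}(C)$. For nodal $C$ the map $v\mapsto\alpha_v$ is still injective. Indeed, $F$ is bijective on the kernel of the map from $H^1(\wC,\cO)$ to the cohomology of the normalization. The pair $(F,\alpha)$ is a Hasse--Witt triple in the sense of Moonen \cite{moo}.

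To treat iterates of Frobenius we need to restrict $F$ to subspaces.\\

{\bf Definition:} A {\it system} $R$ in $Q_\chi$ consists of a dense open set $U_m\subset{\mathcal P}_m$ and a subbundle $R\subset Q_\chi|_{U_m}$, for each large $m$, with the following property. Let $C_1\in U_m$ and $C_2\in U_{m'}$ be smooth curves, over any algebraically closed extension of $k$, such that $C=C_1+C_2$ lies in ${\mathcal P}_{m+m'}$. Then $C\in U_{m+m'}$, and $R(C)$ is the preimage of $R(C_1)\oplus R(C_2)$ in $Q_\chi(C)$.\\

The basic example is $R=Q_\chi$; it is the only one needed for Theorems \ref{anumber} and \ref{bertini}. For a system $R$ and $C\in U_m$ put
$$A(C)=\{\alpha_v\;;\;v\in R(C),\ Fv=0\}\subset\Omega_{\chi^p}(C),\qquad B(C)=(FR(C))^{\perp}\subset\Omega_{\chi^{-p}}(C),$$
$$e(C)=\min\{\dim A(C),\dim B(C)\}.$$
Thus $e(C)=0$ means that $F|_{R(C)}$ has maximal rank. Let $e(m)$ be the generic, hence minimal, value of $e(C)$ on $U_m$. Let $G_m\subset U_m$ be the dense open set of smooth curves with $e(C)=e(m)$. Over $G_m$ both $A$ and $B$ are vector bundles.

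\begin{lem}\label{add} (a) For $C=C_1+C_2$ as in the definition, $A(C)=A(C_1)\oplus A(C_2)$ and $B(C)=B(C_1)\oplus B(C_2)$.\\
(b) There is a constant $\delta$ with $\dim A(C)-\dim B(C)=m\delta$ for all $C\in U_m$.\\
(c) In (a) we have $e(C)=e(C_1)+e(C_2)$. Moreover $e(m)=O(m)$.
\end{lem}

{\sc Proof:} Let $K_\chi$ be the kernel of the surjection $Q_\chi(C)\to Q_\chi(C_1)\oplus Q_\chi(C_2)$. It is contained in $R(C)$, and $F:K_\chi\to K_{\chi^p}$ is bijective. So (a) follows from the snake lemma. The difference in (b) is $\rank R-\rank Q_{\chi^p}$. It depends only on $m$, and it is additive in $m$ by (a), hence proportional to $m$. Its sign is therefore constant, which gives the first claim in (c). It follows that $e(m+m')\le e(m)+e(m')$ for large $m,m'$.\hfill$\Box$\\

For smooth $C$ let $H_\chi(C)$ be the $\chi$-eigenspace of $H^1_{dR}(\wC)$. It is an extension of $Q_\chi$ by $\Omega_\chi$, and it is dual to $H_{\chi^{-1}}$. The Frobenius $F:H_\chi\to H_{\chi^p}$ has kernel $\Omega_\chi$, so it induces an injection of $Q_\chi$ into $H_{\chi^p}$. Let $M(R)\subset H_{\chi^p}$ be the image of $R$, and write $M=M(R)$. Then
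\begin{gather}A=M\cap\Omega_{\chi^p},\qquad B=M^{\perp}\cap\Omega_{\chi^{-p}}.\label{AB}\end{gather}
The linearization of $F$ is horizontal for the canonical connection on the Frobenius pull back and the Gauss--Manin connection \cite{katz}. Hence $M$ and $M^\perp$ are stable under the Gauss--Manin connection.

\begin{lem}\label{next} Suppose that $e(m)=0$ for all large $m$. If $\delta\le0$, there is a system $R'$ with $M(R')=FM$. If $\delta\ge0$, there is a system $R'$ with $M(R')=F(M^\perp)$.
\end{lem}

{\sc Proof:} Shrink $U_m$ to the set where $e(C)=0$; this is compatible with unions by Lemma \ref{add}. If $\delta\le0$, then $F|_R$ is injective on fibres, and we take $R'=FR\subset Q_{\chi^p}$. If $\delta\ge0$, then $F|_R$ is surjective on fibres. So $A$ is a subbundle of $\Omega_{\chi^p}$, and we let $R'\subset Q_{\chi^{-p}}$ be its annihilator. In both cases the condition on unions follows from Lemma \ref{add} and its proof. For smooth curves $R'$ is the image of $M$, resp.\ of $M^\perp$, modulo the Hodge filtration.\hfill$\Box$

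\section{Smoothing a union of two curves}
\label{smooth}

In this section and the next we fix a system $R$ in $Q_\chi$.

Let $C=C_1+C_2$ be as in the definition of a system. Let $f_1,f_2$ be equations of $C_1,C_2$, and let $g$ be a section of $L^{m+m'}$. For $\alpha=(\alpha_1,\alpha_2)\in A(C)$ we make two choices. First, let $\hat\alpha_i$ be a rational section of $\Omega^1_X|_{\wC_i}$ lifting $\alpha_i$. Second, for each $P\in\wC$ let $\theta_P$ be a $1$-form on $X$, regular near $P$, which restricts to $\alpha_i$ on each $\wC_i$ through $P$. On $\wC_i$ the difference $\theta_P-\hat\alpha_i$ is a multiple of $df_i$. For $\beta=(\beta_1,\beta_2)\in B(C)$ put
\begin{gather}q(\alpha,\beta)=\sum_{i=1,2}\ \sum_{P\in\wC_i}\Res_P\Big(\frac{g}{f_{3-i}}\cdot\frac{\theta_P-\hat\alpha_i}{df_i}\cdot\beta_i\Big).\label{qdef}\end{gather}
By the residue theorem this does not depend on $\hat\alpha_i$. It does not depend on $\theta_P$ either, since at a node the value of $\theta_P$ is determined by $\alpha_1$ and $\alpha_2$. So $q$ is a bilinear form on $A(C)\times B(C)$. The next lemma is a form of the classical description of the variation of the Hasse--Witt matrix by the Kodaira--Spencer class.

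\begin{lem}\label{first} We have $e(m+m')\le e(C_1)+e(C_2)-\rank q$.
\end{lem}

{\sc Proof:} Put $f=f_1f_2$ and consider the family $C_\varepsilon$ given by $f+\varepsilon g=0$. Let $v\in R(C)$ satisfy $Fv=0$, and put $\alpha=\alpha_v$. Cover $\wC$ by affine open subsets of $X$. Lift the cocycle $v_{\mu\nu}$ and the cochain $u_\mu$ to functions on these sets, so that
\begin{gather}v_{\mu\nu}^p-u_\nu+u_\mu=f\,r_{\mu\nu}\label{coc}\end{gather}
with local sections $r_{\mu\nu}$ of $\pi^*L^{-m-m'}$. Extend $v$ to a section $\tilde v$ of $R$ modulo $\varepsilon^2$. It is represented by a cocycle congruent to $v_{\mu\nu}$ modulo $\varepsilon$, and such a cocycle has $p$-th power $v_{\mu\nu}^p$ modulo $\varepsilon^2$. Since $f=-\varepsilon g$ on $\wC_\varepsilon$, we obtain
$$F\tilde v=-\varepsilon\,[g\,r_{\mu\nu}].$$
Differentiate (\ref{coc}) and restrict to $\wC_i$. This gives $du_\mu-du_\nu=f_{3-i}\,r_{\mu\nu}\,df_i$. Therefore, on $\wC_i$,
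$$g\,r_{\mu\nu}=s_\mu-s_\nu,\qquad s_\mu=\frac{g}{f_{3-i}}\cdot\frac{du_\mu-\hat\alpha_i}{df_i}.$$
We may take $\theta_P=du_\mu$ in (\ref{qdef}). By the residue description of Serre duality, the pairing of $[g\,r_{\mu\nu}]$ with $\beta$ is then $\pm q(\alpha,\beta)$, with a universal sign.

Thus $\pm q$ is the derivative at $\varepsilon=0$ of the linearization of $F|_R$, viewed as a map from its kernel to its cokernel. The generic rank of a matrix of power series is at least its rank at $\varepsilon=0$ plus the rank of this derivative. Now use Lemma \ref{add}(c).\hfill$\Box$\\

For a character $\psi$ let $\lambda_\psi$ be the line bundle $\cN_\psi\otimes\cO_\TT(1)$ on $\TT$. If a smooth curve $C\in{\mathcal P}_m$ contains the contact element $\xi$, then each $\alpha\in\Omega_\psi(C)$ has a value $\alpha(\xi)$ in the fibre $\lambda_\psi(\xi)$. This line does not depend on $C$. If $C_1$ and $C_2$ both contain $\xi_1,\ldots,\xi_N$, we can therefore define
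$$\rho_A:A(C_1)\oplus A(C_2)\longrightarrow\bigoplus_{j=1}^N\lambda_{\chi^p}(\xi_j),\qquad(\alpha_1,\alpha_2)\mapsto(\alpha_2(\xi_j)-\alpha_1(\xi_j))_j.$$
In the same way we define $\rho_B$, with $B$ and $\chi^{-p}$ in place of $A$ and $\chi^p$.

\begin{pro}\label{tangent} Let $C_1\in G_m$ and $C_2\in G_{m'}$. Suppose that they do not meet on $D$, and that their intersection multiplicity is two at $P_1,\ldots,P_N$ and one at all other common points. Let $\xi_j$ be the common contact element at $P_j$. Suppose that there are sections $h$ of $L^{m'}$ and $g$ of $L^{m+m'}$ whose restrictions to $C_1$ have a simple zero at each $P_j$. If $\rho_A$ and $\rho_B$ are surjective, then
$$e(m+m')\le e(m)+e(m')-N.$$
\end{pro}

{\sc Proof:} Work over $S=k[[\tau]]$. Keep $C_1$ constant and deform $C_2$ by the equation $f_2+\tau h$. Both families lie in the sets $G_m$, $G_{m'}$. So the spaces $A$ and $B$ of the two curves are free $S$-modules which commute with base change. The local equations below show that the generic fibres meet transversally. Hence the form $q$ attached to $g$ is defined over an algebraic closure of $k((\tau))$. We evaluate it on elements $\alpha,\beta$ defined over $S$.

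The intersection $\wC_1\cap\wC_2$ is finite over $S$. Choose $\hat\alpha_i$ regular on an affine open subset of $\wC_i$ which contains this intersection and is the complement of a divisor finite and flat over $S$. The terms of (\ref{qdef}) along that divisor are the pairing of $\beta_i$ with a class in $H^1(\wC_i,\cO)$ defined over $S$. So their sum lies in $S$. The only other terms come from the nodes.

Near a closed point of $\wC_1\cap\wC_2$ the covering $\pi$ is \'etale. Choose formal coordinates $x,y$ and trivializations on $Y$ such that the two equations are $y$ and $y-\varphi(x)$, with $\varphi\in S[[x]]$. On the $i$-th curve write
$$\alpha_i=a_i\,dx,\qquad\beta_i=b_i\,dx,$$
$$\hat\alpha_1=a_1\,dx+c_1\,dy,\qquad\hat\alpha_2=a_2\,dx+c_2\,d(y-\varphi),$$
with $a_i,b_i,c_i\in S[[x]]$. At a node $P$ of the generic fibre, that is, at a zero of $\varphi$, the value of $\theta_P$ is
$$a_1\,dx+w\,dy=a_2\,dx+w\,d(y-\varphi),\qquad w=(a_2-a_1)/\varphi'.$$
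The residues on the two curves are $-gb_1(w-c_1)/\varphi'$ and $gb_2(w-c_2)/\varphi'$. Their sum is the value at $P$ of
\begin{gather}g\cdot\frac{(a_2-a_1)(b_2-b_1)}{\varphi'^{\,2}}+g\cdot\frac{b_1c_1-b_2c_2}{\varphi'}.\label{node}\end{gather}

If the special fibres are transversal at the point in question, then $\varphi'$ is a unit and (\ref{node}) lies in $S$. Now take a point over $P_j$. The assumptions on the intersection multiplicity and on $h$ give
$$\varphi=x(x-x_0)\cdot({\rm unit}),\qquad x_0\in\tau S^\times.$$
Also $g(x,0)=x\cdot({\rm unit})$. So the node $x=0$ contributes nothing. At the node $x=x_0$ both $g$ and $\varphi'$ lie in $\tau S^\times$. Its contribution is therefore congruent modulo $S$ to
$$\kappa_j\,\tau^{-1}\,\big((a_2-a_1)(b_2-b_1)\big)\big|_{x=\tau=0},$$
where $\kappa_j\in k^\times$ depends only on the data on $Y$.

The forms $\alpha_i$ and $\beta_i$ belong to mutually inverse characters. Hence all $t$ points over $P_j$ give the same contribution. Trivialize the lines $\lambda_{\chi^{\pm p}}(\xi_j)$ by means of $dx$ and one point over $P_j$. We find that $\tau q$ takes values in $S$, and that
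$$\tau\,q(\alpha,\beta)\equiv t\sum_{j=1}^N\kappa_j\,\rho_A(\alpha)_j\,\rho_B(\beta)_j\pmod\tau.$$
Since $t\ne0$ in $k$ and $\rho_A,\rho_B$ are surjective, the right hand side has rank $N$. So $\rank q\ge N$, and Lemma \ref{first} applies.\hfill$\Box$

\section{Descent of differentials to the surface}
\label{descent}

We will need $O(m)$ tangencies in a linear system of dimension of order $m^2$. The following lemma provides them.

\begin{lem}\label{jets} There is a constant $c$ with the following property. Let $m\ge c(1+\sqrt N)$, let $P_1,\ldots,P_N\in Y$ be general, and let $\Sigma$ be any finite subscheme of length at most $9$ disjoint from these points. Then the map
$$H^0(Y,L^m)\longrightarrow H^0(\Sigma,L^m)\oplus\bigoplus_{j=1}^NL^m/{\mathfrak m}_{P_j}^3L^m$$
is surjective.
\end{lem}

{\sc Proof:} Let $r=\lceil\sqrt N\rceil$. Choose general sections $s_1,\ldots,s_r,s'_1,\ldots,s'_r$ of $L$, and a common zero $P_{ij}$ of $s_i$ and $s'_j$ for each $i,j$. The product of the cubes of the other $2r-2$ sections does not vanish at $P_{ij}$, and it vanishes to order at least three at the other chosen points. So the assertion holds with $\Sigma=\emptyset$ for these points and $m\ge6r$. By semicontinuity it holds with $\Sigma=\emptyset$ for $N$ general points.

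Put $I=\bigcap_j{\mathfrak m}_{P_j}^3$. With Serre vanishing we get $H^1(I\otimes L^n)=0$ and $H^2(I\otimes L^{n-1})=0$ for $n=6r+n_0$, where $n_0$ is a constant. By Castelnuovo--Mumford regularity \cite[Lecture 14]{mum}, the sheaf $I\otimes L^{n+1}$ is globally generated. Take a section of it which vanishes nowhere on $\Sigma$, and multiply it by sections of $L^{m-n-1}$. These surject onto $H^0(\Sigma,L^{m-n-1})$ if $m-n-1\ge8$.\hfill$\Box$\\

Let $m$ be large, let $m\le m'\le2m$, and let $N\le\max\{e(m),e(m')\}+1$. By Lemma \ref{add}(c), Lemma \ref{jets} applies in the degrees $m$, $m'$ and $m+m'$. For $\underline\xi=(\xi_1,\ldots,\xi_N)\in\TT^N$ let $\Lambda_m(\underline\xi)\subset|L^m|$ be the linear system of curves containing all $\xi_j$. For general $\underline\xi$ the following two statements hold.

(I) A general $C\in\Lambda_m(\underline\xi)$ lies in $G_m$, and evaluation at $\xi_1,\ldots,\xi_N$ has maximal rank on both $A(C)$ and $B(C)$. The same holds for $m'$.

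To see this, consider the tuples $(C,P_1,\ldots,P_N)$, where the $P_j$ are distinct smooth points of $C$ at which the surjectivity of Lemma \ref{jets} holds with $\Sigma=\emptyset$. They form an open subset of a projective bundle over an open subset of $Y^N$, hence an irreducible variety. This variety dominates $\TT^N$. It is also smooth over $|L^m|$, so it dominates $|L^m|$. The conditions in (I) define an open subset of it. This subset is non-empty, because evaluation at general points of an integral curve has maximal rank on any space of sections of a line bundle.

(II) General curves $C_1\in\Lambda_m(\underline\xi)$ and $C_2\in\Lambda_{m'}(\underline\xi)$ satisfy the hypotheses of Proposition \ref{tangent}, except possibly the surjectivity of $\rho_A$ and $\rho_B$.

Indeed, fix $C_1$. By Lemma \ref{jets} we can prescribe jets of order two at the $P_j$. This gives the multiplicity two and the sections $h$ and $g$. Tangency to $C_1$ at another given point imposes two conditions on $C_2$, and passing through a point of $C_1\cap D$ imposes one.

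\begin{lem}\label{mono} For large $m$ and $m\le m'\le2m$ we have $e(m+m')\le\min\{e(m),e(m')\}$.
\end{lem}

{\sc Proof:} Take $N=\max\{e(m),e(m')\}$. By (I), the maps $\rho_A$ and $\rho_B$ are already surjective on the summands coming from one of the two curves. Apply Proposition \ref{tangent}.\hfill$\Box$

\begin{pro}\label{glue} Let $m$ be large and suppose that $e(2m)\ge e(m)>0$. Then one of the following holds.\\
(a) For $C\in G_m$ we have $\dim A(C)=e(m)\le\dim Z_{\chi^p}$.\\
(b) For $C\in G_m$ we have $\dim B(C)=e(m)\le\dim Z_{\chi^{-p}}$.\\
If $R=Q_\chi$, then $Z$ may be replaced by $E$.
\end{pro}

{\sc Proof:} Put $e=e(m)$, and take $m'=m$ and $N=e+1$. By Proposition \ref{tangent}, for general $(\underline\xi,C_1,C_2)$ one of the maps $\rho_A,\rho_B$ is not surjective. These triples form an irreducible variety, so we may assume that it is always the same map. We treat $\rho_A$ and put $\psi=\chi^p$. The argument for $\rho_B$ is identical, with $\chi^{-p}$ and $M^\perp$ in place of $\chi^p$ and $M$.

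By (I) we must have $\dim A(C)=e$. The images of $A(C_1)$ and $A(C_2)$ in $\bigoplus_{j\le e+1}\lambda_\psi(\xi_j)$ are then hyperplanes which do not span. So they coincide. Evaluation at $\xi_1,\ldots,\xi_e$ is bijective on both spaces, and we conclude:
\begin{gather}\alpha_1(\xi_j)=\alpha_2(\xi_j)\ \mbox{ for all }j\le e\quad\Longrightarrow\quad\alpha_1(\xi_{e+1})=\alpha_2(\xi_{e+1}).\label{indep}\end{gather}

{\it Step 1: a rational section.} Fix general $\xi_1,\ldots,\xi_e$ and put $\Lambda=\Lambda_m(\xi_1,\ldots,\xi_e)$. Let $U\subset\Lambda\cap G_m$ be the dense open set where evaluation at these elements is bijective on $A(C)$. Fix a vector of values, and let $\alpha_C\in A(C)$ be the form with these values. It depends regularly on $C\in U$.

Let $\TT^\circ\subset\TT$ be the complement of the fibres over $P_1,\ldots,P_e$. Let $\cC$ be the variety of pairs $(C,P)$ with $C\in\Lambda$ and $P\ne P_1,\ldots,P_e$ a smooth point of $C$. By Lemma \ref{jets}, the map
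$$\gamma:\cC\longrightarrow\TT^\circ,\qquad(C,P)\mapsto(P,T_PC)$$
is surjective, and it makes $\cC$ an open subset of a Zariski locally trivial projective bundle. The forms $\alpha_C$ define a regular section of $\gamma^*\lambda_\psi$ on the part $\cC_U$ of $\cC$ over $U$. By (\ref{indep}) this section is constant on the general fibre of $\gamma$. Hence it is the pull back of a rational section $\Phi$ of $\lambda_\psi$. As $\gamma$ is flat, $\Phi$ is regular on $\gamma(\cC_U)$.

{\it Step 2: $\Phi$ is a $1$-form.} Let $\Delta\subset\TT^\circ$ be a prime divisor. Then $\gamma^{-1}(\Delta)$ is irreducible of dimension $\dim\Lambda$. Choose $\xi\in\Delta$ and $\xi'\in\TT^\circ-\Delta$ over distinct points of $Y$. By Lemma \ref{jets}, the members of $\Lambda$ containing $\xi$ and $\xi'$ separate first order jets at all other points, and some of them are smooth at the base points. So a general one is smooth, hence irreducible. Its tangent lines meet $\Delta$ in a finite non-empty set. Thus $\gamma^{-1}(\Delta)\to\Lambda$ has a finite non-empty fibre, and is therefore dominant. It follows that $\gamma(\cC_U)$ meets $\Delta$, so that $\Phi$ has no pole along $\Delta$. The complement of $\TT^\circ$ has codimension two. Hence
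$$\Phi\in H^0(\TT,\lambda_\psi)=H^0(Y,\cN_\psi\otimes\Omega^1_Y),\qquad\Phi|_{\wC}=\alpha_C\ \mbox{ for }C\in U.$$

{\it Step 3: $\Phi$ is closed.} Suppose not, and choose $C\in U$, with equation $f$, such that the $2$-form $d\Phi$ on $X$ does not vanish identically along $\wC$. Let $g\in H^0(Y,L^m(-D))$ vanish on $\xi_1,\ldots,\xi_e$. Then $f+\varepsilon g$ defines a tangent vector to $\Lambda$. We compute the Gauss--Manin derivative of $[\alpha_C]$ in this direction, using local lifts $\partial_\mu$ of the tangent vector to the family of curves $\wC$.

Near $C\cap D$ take coordinates $x,y$ with $x$ an equation of $D$. There we use the lift whose component along $Y$ is $-(g/f_y)\,\partial/\partial y$. It extends to $X$ and is divisible by $x$. So all contractions $\iota_{\partial_\mu}\Phi$ are regular on $\wC$. The derivative is represented by the \v{C}ech--de Rham cocycle consisting of the Lie derivatives
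$$\iota_{\partial_\mu}d\Phi+d(\iota_{\partial_\mu}\Phi)$$
and the functions $\iota_{\partial_\nu-\partial_\mu}\Phi$. Subtracting the coboundary of $(\iota_{\partial_\mu}\Phi)$, we see that it is the class of the regular form $\pm g\cdot d\Phi/df$ on $\wC$. Since $M$ is stable under the connection, (\ref{AB}) shows that this form lies in $A(C)$.

The linear map $g\mapsto g\cdot d\Phi/df$ has kernel contained in $kf$. Therefore
$$h^0(Y,L^m(-D))-2e-1\le e.$$
This is false for large $m$, since $e=O(m)$. So $\Phi\in Z_\psi$. Letting the vector of values run through a basis, we obtain $e$ linearly independent elements of $Z_\psi$.

{\it Step 4: the case $R=Q_\chi$.} Now all $\alpha_C$ are exact. On $X-\pi^{-1}(D)$ the Cartier operator commutes with restriction to smooth curves. So the image of $\Phi$ under the Cartier operator vanishes on the tangent lines of all $\wC$ with $C\in U$. These lines are dense, hence the image is zero and $\Phi$ is exact.\hfill$\Box$

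\begin{lem}\label{limit} Let $e_0$ be an integer. Suppose that for all large $m$ we have $e(m)\ge e_0$, and that $e(2m)<e(m)$ whenever $m$ is large and $e(m)>e_0$. Then $e(m)=e_0$ for all large $m$.
\end{lem}

{\sc Proof:} By repeated doubling we find a large $m$ with $e(m)=e_0$. By Lemma \ref{mono} the same value is taken on the interval $[2m,3m]$, and inductively on all intervals $[2^jm,3^jm]$. These contain every large integer.\hfill$\Box$

\section{Hasse--Witt matrices and Newton polygons}
\label{newton}

Write $\deg\cL_\chi$ for the intersection number of $\cL_\chi$ with $L$.

\begin{satz}\label{anumber} Let $\chi$ be a character of $T$ and put $\delta=\deg\cL_{\chi^p}-\deg\cL_\chi$. For all large $m$ and general $C\in|L^m|$, the kernel of
$$F:H^1(C,\cL_\chi)\longrightarrow H^1(C,\cL_{\chi^p})$$
has dimension $\max\{\dim E_{\chi^p},\ \dim E_{\chi^{-p}}+m\delta\}$. The $a$-number of $\wC$ is the sum of these numbers over all $\chi$.
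\end{satz}

{\sc Proof:} Take $R=Q_\chi$. Since $\wC$ is connected, $\cL_\chi$ and $\cL_{\chi^p}$ have equally many sections on $C$. So by Riemann--Roch, $\delta$ is the constant of Lemma \ref{add}(b).

Restriction maps $E_{\chi^p}$ to $A(C)$ and $E_{\chi^{-p}}$ to $B(C)$. For large $m$ and general $C$ both maps are injective. Indeed, evaluation at a fixed number of general contact elements is injective on these two spaces, and a general curve through such elements lies in $G_m$, as in (I). Hence $e(m)\ge e_0$ for large $m$, where
$$e_0=\begin{cases}\dim E_{\chi^p}&\mbox{if }\delta<0,\\ \max\{\dim E_{\chi^p},\dim E_{\chi^{-p}}\}&\mbox{if }\delta=0,\\ \dim E_{\chi^{-p}}&\mbox{if }\delta>0.\end{cases}$$
Case (a) of Proposition \ref{glue} requires $\delta\le0$, and case (b) requires $\delta\ge0$. In both cases it gives $e(m)\le e_0$. So Lemma \ref{limit} applies and yields $e(m)=e_0$ for large $m$. This is the asserted formula.\hfill$\Box$\\

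Let $W$ be the ring of Witt vectors of $k$. For smooth $C$ the Teichm\"uller lifts of the characters decompose $H^1_{crys}(\wC/W)$ into summands ${\mathbb H}_\chi$ with reductions $H_\chi$, and $F$ maps ${\mathbb H}_\chi$ to ${\mathbb H}_{\chi^p}$. Fix $\chi$, put $\chi_i=\chi^{p^i}$, and let $r$ be the length of this Frobenius orbit. Put
$$c_i=\dim H^1(C,\cL_{\chi_i}),\qquad h=\rank{\mathbb H}_\chi.$$

\begin{satz}\label{muord} Suppose that $Z_{\chi_i}=Z_{\chi_i^{-1}}=0$ for all $i$. Then for all large $m$ and general $C\in|L^m|$, the slopes of $F^r$ on ${\mathbb H}_\chi$ are the integers
$$\#\{i\in{\mathbb Z}/r\;;\;c_i<n\},\qquad n=1,\ldots,h.$$
\end{satz}

{\sc Proof:} Let $R$ be any system in one of the $Q_{\chi_i^{\pm1}}$. Proposition \ref{glue} and Lemma \ref{limit} show that $e(m)=0$ for large $m$. By (\ref{AB}) this says that, for general $C$, the space $M=M(R)$ is {\it transversal}: either it meets the Hodge filtration in zero, or together with the Hodge filtration it spans the ambient eigenspace. Note that $M$ is transversal if and only if $M^\perp$ is.

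Put $d=c_0$. Let $V$ be the Verschiebung, and define $M_i\subset H_{\chi_i}$ by
$$M_1=FH_{\chi_0},\qquad M_{i+1}=\begin{cases}FM_i&\mbox{if }d\le c_i,\\ V^{-1}M_i&\mbox{if }d>c_i.\end{cases}$$
The sign of $d-c_i$ does not depend on $m$. If $M_i$ is transversal of dimension $d$, then $M_{i+1}$ has dimension $d$. We have $M_1=M(Q_{\chi_0})$ and $(V^{-1}M_i)^\perp=F(M_i^\perp)$. So Lemma \ref{next} shows inductively that $M_i$ or $M_i^\perp$ is of the form $M(R)$ for a system $R$. Hence, for large $m$ and general $C$, all of $M_1,\ldots,M_r$ are transversal of dimension $d$. Since $d=c_r$, it follows that $M_{r+1}=M_1$.

We pass to slopes by the usual exterior power argument \cite{slope}. The map $F:{\mathbb H}_{\chi_i}\to{\mathbb H}_{\chi_{i+1}}$ has the elementary divisor $1$ with multiplicity $c_i$, and its other elementary divisors are $p$. So for each $n$ the map
$$F_{i,n}=p^{-\max\{0,n-c_i\}}\textstyle\bigwedge^nF$$
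is integral. Therefore the Newton polygon of $F^r$ lies on or above the polygon
$$P(n)=\sum_{i\in{\mathbb Z}/r}\max\{0,n-c_i\},$$
and the two polygons have the same end points.

We claim that modulo $p$ the map $F_{i,d}$ sends the line $\bigwedge^dM_i$ onto $\bigwedge^dM_{i+1}$. For $d\le c_i$ this is clear. For $d>c_i$, lift a basis of $M_i$ to elements
$$x_1,\ldots,x_{c_i},\ Vy_1,\ldots,Vy_{d-c_i},$$
where the $x_j$ give a basis of $Q_{\chi_i}$. The image of their wedge product is the wedge product of the $Fx_j$ and the $y_j$. These reduce to a basis of $V^{-1}M_i$, which proves the claim.

Thus the composite of the $F_{i,d}$ around the orbit is not nilpotent modulo $p$, and so it has a slope zero. This means that the Newton polygon meets $P$ at $n=c_0$. Replacing $\chi$ by the other members of its orbit, we see that it meets $P$ at every break point of $P$. By convexity the two polygons coincide.\hfill$\Box$\\

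{\it Remark:} Suppose that the exponent of $T$ is less than $p$. Then $Z_\chi$ is the $\chi$-eigenspace of the closed regular $1$-forms on the smooth locus of $X$. To see this, use the local coordinates of section \ref{eigen} along $D_\chi$. A section of $\cN_\chi\otimes\Omega^1_Y$ has the form $z^{a-s}(u\,dx+v\,dy)$, and it is regular on $X$ if and only if $x$ divides $v$. The coefficient of $z^{a-s-1}dz\wedge dy$ in its differential is $(a-s)v(0,y)$, and $0<s-a<p$.

For example, let $Y={\mathbb P}^2$ and let $D$ be any strict normal crossings curve. Then $Z_\chi$ lies in $H^0(\Omega^1(\log D_\chi)\otimes\cL_\chi)$. For $\chi\ne1$ we have $\deg\cL_\chi<0$, so this space is zero by the residue sequence. For $\chi=1$ it is $H^0(\Omega^1)=0$. Hence Theorem \ref{muord} applies to all characters.

\section{Ordinary curves in projective varieties}
\label{ordin}

For a smooth connected projective variety $Y$ put
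$$a(Y)=\dim\ker\big(F\,|\,H^1(Y,\cO_Y)\big).$$
By \cite{ser} this is the dimension of the space of exact regular $1$-forms on $Y$. For curves and abelian varieties it is the usual $a$-number. It vanishes if $Y$ is ordinary, and for curves and abelian varieties the converse holds.

\begin{satz}\label{bertini} Let $Y\subset{\mathbb P}^N_k$ be smooth, connected and projective of dimension $n\ge2$. Let $m_1$ be large, and let each of $m_2,\ldots,m_{n-1}$ be large in terms of the preceding ones. Then the intersection $C$ of $Y$ with general hypersurfaces of degrees $m_1,\ldots,m_{n-1}$ satisfies
$$a(C)=a(Y).$$
In particular, $C$ is ordinary if and only if $F$ is bijective on $H^1(Y,\cO_Y)$. A general hypersurface section of any sufficiently large degree of an ordinary surface is ordinary.
\end{satz}

{\sc Proof:} For $n=2$ this is Theorem \ref{anumber} with $T=1$. In general, let $Y'$ be a smooth hypersurface section of large degree. By Serre duality and Serre vanishing, the map $H^1(Y,\cO_Y)\to H^1(Y',\cO_{Y'})$ is injective, and it is bijective if $n\ge3$. By induction we find one smooth curve $C$ of the given multidegree such that $H^1(Y,\cO_Y)\to H^1(C,\cO_C)$ is injective and $a(C)\le a(Y)$. Both conditions are open in the irreducible family of smooth complete intersections. Together they imply $a(C)=a(Y)$.\hfill$\Box$

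\begin{kor} Every abelian variety $A\ne0$ over $k$ is a quotient of the Jacobian of a smooth curve with the same $a$-number. In particular, every ordinary abelian variety is a quotient of an ordinary Jacobian.
\end{kor}

{\sc Proof:} We may assume $\dim A\ge2$. Take $C\subset A$ as in Theorem \ref{bertini}. Since $H^1(A,\cO_A)$ injects into $H^1(C,\cO_C)$, the curve $C$ lies in no translate of a proper abelian subvariety. So its Jacobian maps onto $A$.\hfill$\Box$

\begin{kor} Let $X\to Y$ be an abelian covering of surfaces as in section \ref{eigen}, with $X$ smooth and with group of exponent dividing $p-1$. For all large $m$, the preimage in $X$ of a general curve in $|L^m|$ is ordinary if and only if $F$ is bijective on $H^1(X,\cO_X)$.
\end{kor}

{\sc Proof:} Here $\chi^p=\chi$ for all $\chi$, so $\delta=0$ in Theorem \ref{anumber}. Thus the preimage is ordinary if and only if all $E_\chi$ vanish. By the remark after Theorem \ref{muord}, the sum of the $E_\chi$ is the space of exact regular $1$-forms on $X$.\hfill$\Box$\\

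{\it Remark:} The degree has to be large even on an ordinary surface. For $p=2$ the Fermat cubic surface is rational, hence ordinary, while all its smooth plane sections are supersingular elliptic curves.

\end{document}
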